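\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Stab}{Stab}
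\DeclareMathOperator{\ST}{ST}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\Der}{Der}

\title[General tensor products on K3 surfaces]{Cohomology of general tensor products of stable sheaves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the cohomology of the tensor product of two general stable sheaves on a K3 surface of arbitrary Picard rank, unless both moduli spaces are birational to Hilbert schemes of points on K3 surfaces. The answer is read off from a single Harder--Narasimhan filtration, whose type we determine by a finite procedure in the Mukai lattice. In Picard rank one, we also give an inequality guaranteeing that the theta locus of strange duality is a divisor.

The proof rests on the additivity of Mukai's two-form, and on an induction via universal quotients and extensions by simple objects.
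\end{abstract}

\maketitle

\section{Introduction}

Let $E$ and $F$ vary in two moduli spaces of stable sheaves on a smooth projective variety. Riemann--Roch gives the Euler characteristic of $E\otimes F$, but not its individual cohomology groups.

\begin{question}\label{question}
What are the dimensions $h^i(E\otimes F)$ when $E$ and $F$ are general?
\end{question}

These are the values from which the cohomology jumps along Brill--Noether loci. When the Euler characteristic is zero, Question \ref{question} asks whether the theta locus, on which strange duality is built, is a divisor at all.

We study the case of a complex projective K3 surface $X$. Let $\Lambda=H^*_{\rm alg}(X,\ZZ)$ be its Mukai lattice, so that $\la v(E),v(F)\ra=-\chi(E,F)$. Duals and tensor products are derived. We say that $w\in\Lambda$ is \emph{of Hilbert type} if $w^2\le0$, or if there is a class $e\in\Lambda$ with
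\[ e^2=0,\qquad \la e,w\ra=1. \]
The moduli space of stable sheaves of such a class is birational to a Hilbert scheme of $n\ge0$ points on a K3 surface \cite{BM2}. If $w^2>0$ and all pairings with $w$ have a common factor, then $w$ is not of Hilbert type.

To a class with $w^2>0$ we attach a Bridgeland stability condition $\sigma_w$, whose central charge has imaginary part $\la w,-\ra$. It is reached from the Gieseker chamber along a straight line; see Section \ref{sec:adapted}. Our main result answers Question \ref{question} as soon as one of the two classes is not of Hilbert type.

\begin{theorem}\label{thm:main}
Let $v,w$ be Mukai vectors of sheaves with positive-dimensional support that are stable for a generic polarisation $H$. Assume that $w$ is not of Hilbert type, and let $(E,F)\in M_H(v)\times M_H(w)$ be very general. Let $v_1,\dots,v_m$ and $\phi_1>\dots>\phi_m$ be the classes and phases of the Harder--Narasimhan factors of $E^\vee$ with respect to $\sigma_w$. Then
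\[ h^i(E\otimes F)=\sum_{i-1<\phi_j<i}\bigl|\la v_j,w\ra\bigr|\qquad\text{for all }i. \]
Moreover, the $v_j$ and $\phi_j$ are obtained from $v$, $w$ and $H$ by a finite procedure in $\Lambda$, described in Section \ref{sec:HN}.
\end{theorem}

By semicontinuity, the same values of $h^i$ are attained on a dense open set.

\begin{remark}\label{rem:hilbert}
The formula shows that replacing $w$ by $kw$ multiplies each $h^i$ by $k$. This can fail for classes of Hilbert type. The ideal sheaf of two points has $h^1=h^2=1$, while a slope-stable bundle of twice its class has no cohomology. So the hypothesis cannot be dropped, and we do not obtain a formula when both $v$ and $w$ are of Hilbert type.
\end{remark}

For theta divisors, our method gives an explicit criterion that also covers Hilbert type.

\begin{theorem}\label{thm:theta}
Assume that $\Pic X=\ZZ H$. Let $v,w$ be classes of positive square and of positive ranks $r_v,r_w$, such that
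\[ \frac{r_v^2}{v^2}+\frac{r_w^2}{w^2}<\frac12 . \]
Let $(E,F)\in M_H(v)\times M_H(w)$ be general. If $E\otimes F$ has positive slope and Euler characteristic zero, then $H^*(E\otimes F)=0$.
\end{theorem}

\subsection{Previous results}
On $\mathbb P^2$, the cohomology of one general sheaf was computed by G\"ottsche and Hirschowitz \cite{GH}, and Question \ref{question} was answered by Coskun, Huizenga and Kopper \cite{CHK}. Its analogue for quiver representations was solved by Schofield \cite{Sch} and Crawley-Boevey \cite{CB}. Like ours, their formulas are Euler forms of suitable subquotients.

On K3 surfaces, the closest results concern the case where one factor is $\cO_X$. Coskun, Nuer and Yoshioka \cite{CNY} use wall-crossing to study the cohomology of a general stable sheaf in Picard rank one, and Liu \cite{Liu} gives an algorithm for the cohomology of spherical bundles. Marian and Oprea \cite{MO} construct theta divisors, and prove strange duality, on a generic K3 surface when $c_1(v)=c_1(w)=H$ and suitable numerical bounds hold. They do so by specialising to elliptic surfaces. We know of no earlier general answer when both sheaves move.

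\subsection{Proofs}
Mukai's two-form \cite{Mu} is additive in exact triangles. Hence the cone of a morphism between two independent general objects carries a two-form of large rank, and so its stable factors must have large squares (Section \ref{sec:general}). In Section \ref{sec:vanishing} we play this off against the signature of $\Lambda$, which proves the formula in Theorem \ref{thm:main}.

In Section \ref{sec:HN} we follow a Harder--Narasimhan filtration across a wall. We induct via the universal quotients and extensions by a spherical object used in \cite{Yo,Mar,BM2}. The recursion is modelled on the crystal structure for preprojective algebras \cite{KS,BKT}, and for spherical bundles it plays the role of the algorithm of \cite{Liu}. Section \ref{sec:theta} contains the proof of Theorem \ref{thm:theta}, and examples.

\section{General objects via Mukai's two-form}\label{sec:general}

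In this section, we introduce a notion of generality for objects of $D^b(X)$ that passes to their stable factors.

\subsection{Stability conditions}
The lattice $\Lambda$ is even, of signature $(2,\rho(X))$. A \emph{root} is a class $s$ with $s^2=-2$, and $\rho_s(g)=g+\la g,s\ra s$ is its reflection. We write $\ST_S$ for the twist by a spherical object $S$. All stability conditions $\sigma=(Z,\cP)$ lie in Bridgeland's component $\Stab^\dagger(X)$. The \emph{stable factors} of an object are the Jordan--H\"older factors of its Harder--Narasimhan (HN) factors, counted with multiplicity.

A stable object $A$ has $\ext^1(A,A)=v(A)^2+2$. Non-isomorphic stable objects $A,A'$ of the same phase satisfy
\begin{equation}\label{eq:samephase}
\la v(A),v(A')\ra=\ext^1(A,A')\ge0 .
\end{equation}
We collect the known results that we need.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item\label{k:cover} Write $Z=\la\Omega,-\ra$. Then $\Re\Omega$ and $\Im\Omega$ span a positive definite plane $P_\sigma$ that is orthogonal to no root, and $\sigma\mapsto\Omega$ is a covering of a connected component of the set of such vectors. The support property holds, stability is open in $\sigma$, and semistability is closed \cite{Br}.
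\item\label{k:heart} The heart $\cP(0,1]$ is constant along a path on which $\Im Z$ is constant \cite{Ba}.
\item\label{k:root} For every $\sigma$, each root is the class of a semistable spherical object \cite[\S\S6--7]{BM1}.
\item\label{k:FM} If $e$ is primitive and isotropic, and $\sigma$ is generic, then $M_\sigma(e)$ is a K3 surface. Its twisted universal family induces a derived equivalence \cite[\S7]{BM1}.
\item\label{k:HC} If $v^2>0$, $e^2=0$, $\la e,v\ra=1$ and $Z(e)\in\RR Z(v)$, then no object of class $v$ is stable \cite[Theorem 5.7]{BM2}.
\item\label{k:large} For $\omega$ ample with $\omega^2>2$, there is a continuous family $\sigma_{\omega,\beta}$ with $\Omega=\exp(\beta+i\omega)$. An $H$-stable sheaf is $\sigma_{tH,\beta}$-stable for $t\gg0$, provided that $\beta\in\RR H$ lies below its slope \cite[\S14]{Br}, \cite[\S6]{To}.
\item\label{k:dual} The functor $(-)^\vee[1]$ acts on $\Stab^\dagger(X)$, replacing a phase $\phi$ by $1-\phi$. Up to shift, it exchanges $\sigma_{\omega,\beta}$ and $\sigma_{\omega,-\beta}$ \cite[\S2]{BM2}.
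\end{enumerate}
\end{theorem}

\subsection{The two-form of an object}
Fix a model $X_k$ of $X$ over a countable algebraically closed subfield $k\subset\CC$. Every $E\in D^b(X)$ comes from a perfect complex on $X_k\times T$, where $T$ is a smooth affine $k$-variety with $k(T)\subset\CC$. The Kodaira--Spencer map of this family at the generic point gives
\[ \kappa_E\colon\Der_k(\CC)\to\Ext^1(E,E),\qquad
\eta_E(\delta,\delta'):=\operatorname{tr}\bigl(\kappa_E(\delta)\circ\kappa_E(\delta')\bigr)\in H^2(\cO_X)\cong\CC. \]
Neither depends on the choice of $T$.

The alternating form $\eta_E$ is the pull-back of the Serre duality pairing, so $\rk\eta_E\le\ext^1(E,E)$. Up to a universal constant, it is the component in $\Omega^2_T\otimes H^2(\cO_{X_k})$ of the Chern character $\operatorname{ch}_2$ of the family; see \cite[Chapter 10]{HL} and, for complexes, \cite{BF}. Any exact triangle is defined over a suitable $T$. Therefore $E\mapsto\eta_E$ is additive in exact triangles. In particular, if the stable factors of $G$ have classes $g_i$, then
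\begin{equation}\label{eq:rank}
\rk\eta_G\le\sum_i(g_i^2+2).
\end{equation}

\begin{definition}
Let $D\subset\Der_k(\CC)$ be a subspace. An object $E$ is \emph{$D$-general} if $\kappa_E|_D$ is surjective, or equivalently if $\rk\eta_E|_D=\ext^1(E,E)$. For $D=\Der_k(\CC)$ we say that $E$ is \emph{general}, and for $D=\ker\kappa_F$ that it is \emph{general relative to $F$}.
\end{definition}

Rigid objects are $D$-general. Shifts, duals and spherical twists preserve $D$-generality, since they preserve $\ext^1(E,E)$, and $\eta_E$ up to sign. If $(E,F)$ is a point of $M_H(v)\times M_H(w)$ that is generic over $k$, then $F$ is general and $E$ is general relative to $F$. Whenever these two properties hold, $(\kappa_E,\kappa_F)$ is surjective, and so
\begin{equation}\label{eq:pair}
\rk(\eta_F-\eta_E)=\ext^1(F,F)+\ext^1(E,E).
\end{equation}

\begin{lemma}\label{lem:general}
Let $E$ be $D$-general.
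\begin{enumerate}
\item Let $A\to E\to B$ be an exact triangle with $\ext^1(A,A)+\ext^1(B,B)\le\ext^1(E,E)$. Then $A$ and $B$ are $D$-general. The inequality holds if $\Hom(A,B)=0$.
\item For any $\sigma$, the HN factors and the stable factors of $E$ are $D$-general. If $E$ is rigid, its stable factors are spherical.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (1) follows from $\eta_E=\eta_A+\eta_B$. The second is Mukai's Lemma \cite[Lemma 2.5]{BB}.

Part (1) applies to each step of the HN filtration, so for (2) we may assume that $E$ is semistable. Let $A$ be a stable subobject of the same phase, and let $E'\subset E$ be the largest subobject whose Jordan--H\"older factors are all isomorphic to $A$. Then $\Hom(E',E/E')=0$, so by induction we may assume $E=E'$. If $E$ has length $m$, then $\eta_E=m\eta_A$, and
\[ \rk\eta_A|_D=\ext^1(E,E)\ge m^2v(A)^2+2. \]
Thus either $A$ is spherical, or $A$ is $D$-general and $E$ is not rigid.
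\end{proof}

\section{Cohomology via adapted stability conditions}\label{sec:vanishing}

In this section, we prove the formula of Theorem \ref{thm:main}. Throughout, $F$ is a general object, and its class $w$ satisfies $w^2>0$.

\subsection{Adapted stability conditions}\label{sec:adapted}
We call $\sigma$ \emph{adapted to $F$} if $\Im Z=\la w,-\ra$ and $F$ is stable of phase $\frac12$.

Any $\sigma$ for which $F$ is stable can be moved to an adapted one. Let $\ell$ span the line $P_\sigma\cap w^\perp$. After perturbing $\sigma$, no root is orthogonal to $\ell$. After acting by $\widetilde{\mathrm{GL}}{}_2^+(\RR)$, the object $F$ has phase $\frac12$ and
\[ Z=-\la\ell,-\ra+i\la y,-\ra\qquad\text{with } y\in\ell^\perp. \]
The vectors $y$ and $w$ lie in the same positive cone of the hyperbolic space $\ell^\perp$. By Theorem \ref{thm:known}.\eqref{k:cover}, moving $y$ to $w$ along a segment lifts to a path of stability conditions. Along it $\Re Z$ is constant, so $\cP(\frac12)$ is constant by Theorem \ref{thm:known}.\eqref{k:heart}. Hence the endpoint is adapted to $F$. When $F$ is an $H$-stable sheaf and we start from Theorem \ref{thm:known}.\eqref{k:large}, we denote the endpoint by $\sigma_w$.

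\begin{theorem}\label{thm:vanishing}
Assume that $w$ is not of Hilbert type, and that $\sigma$ is adapted to $F$. Let $E\in D^b(X)$ be general relative to $F$, with HN factors of classes $v_j$ and phases $\phi_j$. Then
\[ \ext^i(E,F)=\sum_{i-1<\phi_j<i}\bigl|\la v_j,w\ra\bigr|. \]
\end{theorem}

\subsection{Numerical estimates}
The following three lemmas do not use the hypothesis on the type of $w$.

\begin{lemma}\label{lem:small}
Let $\ell\in w^\perp_\RR$ with $\ell^2>0$, and let $g\in\Lambda$ satisfy $\la g,\ell\ra^2<\ell^2/w^2$. Put $d=\la g,w\ra$. Then $g^2\le d^2/w^2$. If moreover $0<d<w^2$, then either $g^2+2\le d$, or one of $g$ and $w-g$ is an isotropic class $e$ with $\la e,w\ra=1$.
\end{lemma}

\begin{proof}
The orthogonal complement of $w$ and $\ell$ is negative definite, so $w^2g^2<d^2+1$. This proves the first claim. Now let $0<d<w^2$. Then $d-g^2\ge d(w^2-d)/w^2>0$. If $d-g^2=1$, then $d$ and $w^2-d$ are odd, and $(d-1)(w^2-d-1)\le1$. So $d=1$ or $d=w^2-1$, and we take $e=g$ or $e=w-g$ respectively.
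\end{proof}

\begin{lemma}\label{lem:cone}
Let $E$ and $F$ be stable with $\phi(F)<\phi(E)<\phi(F)+1$. Let $G\to F\xrightarrow{f}E$ be an exact triangle with $f\ne0$. Then the stable factors of $G$ have phases in the open interval $(\phi(E)-1,\phi(F))$.
\end{lemma}

\begin{proof}
As $G$ is an extension of $F$ by $E[-1]$, the phases lie in the closed interval. If $\phi(F)$ occurs, then a stable object of that phase maps non-trivially to $G$, and hence isomorphically to $F$. This forces $f=0$. The other endpoint is dual.
\end{proof}

\begin{lemma}\label{lem:core}
Suppose that $v$ and $w$ span a positive definite plane, and that $\la v,w\ra\ge0$. Let $w-v=\sum_ig_i$ with $g_i\in\Lambda\setminus\{0,w,-v\}$, where
\[ g_i=a_iw-b_iv+n_i,\qquad a_i,b_i\ge0,\qquad n_i\perp v,w. \]
If $\sum_i(g_i^2+2)\ge v^2+w^2+4$, then some $g_i$ is isotropic and satisfies either
\begin{enumerate}
\item[(a)] $\la g_i,w\ra=1$ and $\la g_i,v\ra\ge0$, or
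\item[(b)] $\la g_i,v\ra=-1$, $\la g_i,w\ra\le0$ and $v^2\ge4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sum a_i=\sum b_i=1$. Put
\[ p_i=\max\{\la g_i,w\ra,0\}\le a_iw^2,\qquad q_i=\max\{-\la g_i,v\ra,0\}\le b_iv^2, \]
and $\epsilon_i=g_i^2+2-p_i-q_i$. By assumption, $\sum\epsilon_i\ge4=\sum2(a_i+b_i)$. Suppose that the conclusion fails. We will reach a contradiction by showing that $\epsilon_i\le2(a_i+b_i)$, with strict inequality when $a_i>0$.

This is clear if $\epsilon_i\le0$, so we drop the index and assume $\epsilon\ge1$. Since $(aw-bv)^2\le ap+bq$, we have
\[ \epsilon\le2-(1-a)p-(1-b)q+n^2, \]
and the last three terms are non-positive. If $p=q=0$, then $a=b=0$. In that case $g=n$ has square at most $-2$, and $\epsilon\le0$. Hence $p+q\ge1$.

If $\epsilon=2$, then $n=0$, and $a=1$ or $b=1$. As $g\ne w,-v$, we get $a+b>1$.

If $\epsilon=1$, then $p+q=g^2+1$ is odd, and $(1-a-b)(p+q)\le1$. For $p+q\ge3$ this gives $a+b\ge\frac23$. For $p+q=1$ the class $g$ is isotropic. Since (a) and (b) fail, we then have $q=1$ and $v^2=2$, so $b\ge\frac12$. In each case the claim holds.
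\end{proof}

\subsection{The chamber of adapted stability conditions}
For the rest of this section, $w$ is not of Hilbert type and $\sigma$ is adapted to $F$. Its central charge is
\[ Z_\ell=-\la\ell,-\ra+i\la w,-\ra \]
for some $\ell$ in a component $\Pos$ of the positive cone of $w^\perp_\RR$. The hyperplanes orthogonal to the roots of $w^\perp$ divide $\Pos$ into chambers, which are permuted transitively by the reflection group $W$. Let $C$ be the chamber of $\sigma$. By Theorem \ref{thm:known}.\eqref{k:cover} and \eqref{k:heart}, $\sigma$ belongs to a family $\sigma_\ell$, $\ell\in C$, with constant heart $\cA$.

We write $d(A)=\la w,v(A)\ra$. Then $\sigma_\ell$-stability in $\cA$ is stability for the slope $\mu_\ell=\la\ell,-\ra/d$. We call $A\in\cA$ \emph{torsion} if $d(A)=0$, and \emph{torsion-free} if it has no non-zero torsion subobject. All stable factors of a torsion-free object have $d>0$. The stable objects of phase $1$ are the simple torsion objects of $\cA$, and we call the classes of the spherical ones \emph{simple roots}.

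By Theorem \ref{thm:known}.\eqref{k:root} and Lemma \ref{lem:general}, every root of $w^\perp$ that is positive on $C$ is a sum of simple roots. So the simple roots cut out $C$, and their reflections generate $W$. We call a non-zero $x\in\overline{\Pos}$ \emph{nef} if it pairs non-negatively with all simple roots. In that case $\ell+tx\in C$ for all $\ell\in C$ and $t\ge0$. By \eqref{eq:samephase}, the class of a non-spherical simple torsion object is nef.

\begin{lemma}\label{lem:Fstable}
The object $F$ is $\sigma_\ell$-stable for all $\ell\in C$.
\end{lemma}

\begin{proof}
Otherwise it is strictly semistable for some $\ell$. Its stable factors then satisfy $\la g_i,\ell\ra=0$ and $0<d(g_i)<w^2$. Now \eqref{eq:rank} and Lemma \ref{lem:small} give $w^2+2\le\sum d(g_i)=w^2$, which is absurd.
\end{proof}

\subsection{The vanishing theorem}

\begin{proposition}\label{prop:hom}
If $E\in\cA$ is general relative to $F$, then $\Hom(F,E)=0$.
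\end{proposition}

\begin{proof}
By Lemma \ref{lem:general}, some stable factor of a counterexample is again a counterexample. Among all counterexamples that are $\sigma_\ell$-stable for some $\ell\in C$, call those minimising $(d(E),v(E)^2)$ lexicographically \emph{minimal}. Let $E$ be minimal, and let $f\colon F\to E$ be non-zero. Put
\[ v=v(E),\qquad d=d(E),\qquad \bar v=v-\frac d{w^2}\,w\in w^\perp_\RR. \]

\smallskip\noindent
\emph{Step 1: the case $d=0$ and $v^2\le0$ is impossible.}
Here $E$ is simple, so $f$ is surjective. Its kernel $K$ has $\rk\eta_K=w^2+v^2+4$ by \eqref{eq:pair}.

We can choose $\ell\in C$ with $\la v,\ell\ra^2<\ell^2/w^2$. Indeed, start from any $\ell$ and consider $\ell+tv$. If $v^2=0$, let $t\to\infty$. If $v^2=-2$, let $t$ increase to $\la\ell,v\ra/2$; by \eqref{eq:samephase} we remain in $C$.

As $K\subset F$, its stable factors satisfy $d(g_i)>0$ and $\la g_i,\ell\ra\le0$. The latter numbers add up to $-\la v,\ell\ra$. If $K$ is stable, then $\rk\eta_K\le w^2+v^2+2$. Otherwise $\rk\eta_K\le w^2$ by \eqref{eq:rank} and Lemma \ref{lem:small}. Both are contradictions.

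Note that this argument did not use minimality. So $\Hom(F,P)=0$ for every simple torsion object $P$ with $v(P)^2\le0$ that is general relative to $F$.

\smallskip\noindent
\emph{Step 2: we may assume that $\bar v$ is nef, and that $E$ is stable for all $\ell\in C$.}
For $d=0$ this follows from Step 1, so let $d>0$. Any torsion-free counterexample $E'$ with $d(E')=d$ is stable for all $\ell\in C$, since otherwise its stable factors would have smaller $d$. In particular, this applies to $E$.

Let $S$ be a spherical simple torsion object of class $s$, and put $a=\hom(E,S)$. We claim that
\begin{equation}\label{eq:homES}
a=\max\{0,-\la s,v\ra\},
\end{equation}
and that $\rho_s(v)$ is again the class of a minimal counterexample.

If $a>0$, let $E'$ be the kernel of the universal quotient $E\to S^{\oplus a}$. Then $\Hom(E',S)=0$, so $E'$ is general relative to $F$. By Step 1 it is a counterexample, and hence it is stable. From $\eta_{E'}=\eta_E$ we get $(v-as)^2=v^2$, that is, $a=-\la s,v\ra$.

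If $a=0$, then $\la s,v\ra=\ext^1(S,E)$, and $E'=\ST_S(E)$ is the universal extension of $S^{\oplus\la s,v\ra}$ by $E$. It satisfies $\Hom(S,E')=0$, so it is a torsion-free counterexample, and hence stable. This proves the claim.

Thus the set of classes of minimal counterexamples is $W$-invariant. No counterexample is isomorphic to $F$, because $F$ is not general relative to itself. So $\mu_\ell(E)>\mu_\ell(F)=0$ for all $\ell\in C$. By $W$-invariance, $\bar v$ is positive on every chamber, and so it is a non-zero element of $\overline{\Pos}$. Now fix an integral $\ell\in C$, and choose $v$ in its $W$-orbit so that $\la\ell,v\ra$ is smallest. Then $\bar v$ is nef.

\smallskip\noindent
\emph{Step 3: the case $d>0$ and $\bar v^2=0$ is impossible.}
Let $\ell_t=\ell+t\bar v$, so that $\ell_t^2\to\infty$ as $t\to\infty$. Put $r(A)=\la\bar v,v(A)\ra$. The objects $E$ and $F$ have $r=0$, and they are stable for all $t\ge0$. Therefore their subobjects have $r\le0$, and their quotients have $r\ge0$. Torsion objects also have $r\ge0$.

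Let $A$ be a torsion-free subobject or quotient of $E$ or $F$, with $r(A)=0$. Its slope is independent of $t$, and the slopes of its stable factors are bounded on one side by a constant. Hence their classes $g$ have $\la g,\ell_t\ra$ bounded independently of $t$. So Lemma \ref{lem:small} applies to all of them once $t\gg0$.

This holds in particular for the kernel and the image of $f$. If the kernel were non-zero, then \eqref{eq:rank} would give $\rk\eta_F\le w^2$. So $f$ is injective. Let $T$ be the maximal torsion subobject of $E/F$, and let $Q$ be the quotient of $E/F$ by $T$. Then $r(Q)=0$, and $r$ vanishes on all simple factors of $T$.

Let $P$ be a non-spherical simple factor of $T$. Its class has non-negative square and is orthogonal to $\bar v$, so it is proportional to $\bar v$. By \eqref{eq:samephase}, $P$ has no extensions with the factors of $T$ not isomorphic to it, and so $P$ embeds in $T$. As $\Hom(P,E)=0$, we obtain $\Ext^1(P,F)\ne0$. Since $\Hom(P,F)=0$ and $\chi(P,F)=0$, it follows that $\Hom(F,P)\ne0$. By Step 1, $P$ is not general relative to $F$. So the alternating form $\eta_P$ has rank less than two on $D=\ker\kappa_F$, and thus vanishes there.

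Consequently $\eta_E|_D=\eta_Q|_D$. Let $g_i$ be the classes of the stable factors of $Q$ for $t\gg0$, and put $d_i=d(g_i)\ge1$. Since $\sum d_i=d-w^2$ and $v^2=d^2/w^2$, we reach the contradiction
\[ v^2+2\le\sum_i(g_i^2+2)\le\sum_i\Bigl(\frac{d_i^2}{w^2}+2d_i\Bigr)\le\frac{(d-w^2)^2}{w^2}+2(d-w^2)=v^2-w^2. \]

\smallskip\noindent
\emph{Step 4: the case $\bar v^2>0$ is impossible.}
Now $v$ and $w$ span a positive definite plane. Let $\ell_t=\bar v+t\ell$ for $0\le t\le1$, and complete $f$ to a triangle $G\to F\to E$. For $t>0$, Lemma \ref{lem:cone} shows that the class $g$ of any stable factor of $G$ satisfies
\[ Z_{\ell_t}(g)=aZ_{\ell_t}(w)-bZ_{\ell_t}(v),\qquad 0<a,b\le1. \]
In particular $g\ne0,w,-v$. We have $g^2\ge-2$, and $\ker Z_{\ell_t}$ is negative definite for all $t\in[0,1]$. So only finitely many classes $g$ occur.

For fixed $g$, the coefficients $a,b$ are continuous in $t$, and at $t=0$ they give the orthogonal projection of $g$ to the span of $v$ and $w$. Hence, for small $t>0$, the stable factors of $G$ satisfy the hypotheses of Lemma \ref{lem:core}, by \eqref{eq:rank} and \eqref{eq:pair}.

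As $w$ is not of Hilbert type, alternative (b) holds. So $v^2\ge4$, and $G$ has a stable factor $G_i$ such that $e=-v(G_i)$ satisfies
\[ e^2=0,\qquad\la e,v\ra=1,\qquad\la e,w\ra\ge0. \]
The phase of $G_i$ lies in $(\phi(E)-1,0]$, so $d>0$. We distinguish two cases.

\emph{Suppose that $\la e,w\ra>0$.} Put $c=\la e,w\ra/d$ and $\delta=e-cv\in w^\perp_\RR$. Write $e=bv-aw-n$ as in Lemma \ref{lem:core}. Then $1=bv^2-ad$ and $cd=bd-aw^2$, whence
\[ cv^2=1-\frac ad\,(v^2w^2-d^2)\le1,\qquad \delta^2=c(cv^2-2)<0. \]
The lattice spanned by $e$ and $v$ is unimodular, hence primitive, and its only roots are $\pm(v-me)$ with $m=\frac{v^2}2+1$. Since $v^2/m>1$, we have $c\ne1/m$. So $\delta$ is not proportional to a root, and $\delta^\perp$ meets some chamber.

Choose $\gamma\in W$ and $\ell'\in C$ with $\la\ell',\gamma\delta\ra=0$. Then $Z_{\ell'}(\gamma e)=cZ_{\ell'}(\gamma v)$. By Step 2, there is a $\sigma_{\ell'}$-stable object of class $\gamma v$. This contradicts Theorem \ref{thm:known}.\eqref{k:HC}.

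\emph{Suppose that $\la e,w\ra=0$.} Then $G_i[1]$ is a simple torsion object, so $e$ is nef. Let $Y$ be the moduli space of objects of class $e$ for a generic stability condition near $\sigma$. Every $P\in Y$ is a torsion object of $\cA$, so $\Hom(P,E)=0$. If also $\Hom(E,P)=0$ for all $P\in Y$, then $\Ext^*(E,P)$ is always one-dimensional. The equivalence of Theorem \ref{thm:known}.\eqref{k:FM} then takes $E$ to a shift of a line bundle, contradicting $v^2\ge4$.

Thus $E$ surjects onto a simple factor $Q$ of some $P\in Y$. By \eqref{eq:homES} and the nefness of $\bar v$, the object $Q$ is not spherical. As $e$ is nef and isotropic, it is orthogonal to all simple factors of $P$. So $v(Q)$ is proportional to the primitive class $e$, and hence equal to it.

We claim that $E'=\ker(E\to Q)$ is stable for $\ell+te$ when $t\gg0$. It suffices to test subobjects $A$ with $0<d(A)<d$. The stability of $E$ for all $t$ gives $\la e,v(A)\ra\le d(A)/d<1$. Hence $\mu_{\ell+te}(A)\le\mu_\ell(A)<\mu_\ell(E)$, whereas $\mu_{\ell+te}(E')\to\infty$. This proves the claim.

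It follows that $\ext^1(E',E')+\ext^1(Q,Q)=v^2+2$. By Lemma \ref{lem:general}, both $E'$ and $Q$ are general relative to $F$. Step 1 gives $\Hom(F,Q)=0$, so $E'$ is a counterexample. Since $v(E')^2=v^2-2$, this contradicts the minimality of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
First let $E$ be semistable of phase $\phi\in(0,1]$. By Proposition \ref{prop:hom} and Serre duality, $\Ext^2(E,F)=0$. We also have $\Hom(E,F)=0$: this is clear for $\phi=1$, and for $\phi<1$ it is Proposition \ref{prop:hom} for the duals, by Theorem \ref{thm:known}.\eqref{k:dual}. So $\Ext^*(E,F)$ is concentrated in degree one, where it has dimension $\la v(E),w\ra$.

In general, the HN factors $E_j$ of $E$ are general relative to $F$. Hence $\Ext^*(E_j,F)$ is concentrated in degree $\lceil\phi_j\rceil$ and has dimension $|\la v_j,w\ra|$, which is zero for $\phi_j\in\ZZ$. These degrees are non-increasing in $j$. Therefore all connecting maps in the long exact sequences of the HN filtration vanish.
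\end{proof}

\section{Harder--Narasimhan filtrations via spherical twists}\label{sec:HN}

In this section, we complete the proof of Theorem \ref{thm:main}. The \emph{HN type} of an object is the list of classes and phases of its HN factors. We first describe how it changes at a single wall.

\subsection{Crossing one wall}
Fix a stability condition and a phase $\phi$ such that
\[ \cH=\{g\in\Lambda\mid Z(g)\in\RR e^{i\pi\phi}\} \]
has rank two. Note that $\cH_\RR$ meets $\ker Z$, and so it contains a vector of negative square. The category $\cC=\cP(\phi)$ has finite length. The classes of its non-zero objects lie in the half-plane where the \emph{mass} $e^{-i\pi\phi}Z$ is positive, and their masses form a discrete set.

The two orientations of $\cH_\RR$ give two opposite orders on the rays of this half-plane, and hence two notions of stability on $\cC$. We write $\tau_+(G)$ and $\tau_-(G)$ for the corresponding lists of classes of HN factors of $G\in\cC$, from highest to lowest, ignoring zero entries. A root of $\cH$ is \emph{effective} if its mass is positive. By Theorem \ref{thm:known}.\eqref{k:root} and Lemma \ref{lem:general}, it is then a sum of classes of simple spherical objects of $\cC$.

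\begin{lemma}\label{lem:base}
Let $G\in\cC$ be general, of class $g\ne0$, with $\la s,g\ra\ge0$ for all effective roots $s$.
\begin{enumerate}
\item Suppose that $g=s+Ne$, where $s$ is an effective root, $e\in\cH$ is isotropic of positive mass, and $\la s,e\ra=1$. Then, for some $N_1+N_2=N$, the type of $G$ is $(N_1e,\ s+N_2e)$ for the order in which $e$ is higher than $s$, and $(s+N_1e,\ N_2e)$ for the other order.
\item Otherwise, $\tau_+(G)=\tau_-(G)=(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_N$ be the classes of the non-spherical simple factors of $G$. Put $p=\sum g_k$ and $q=g-p$. Since $g^2=p^2+\la p+g,q\ra$, inequality \eqref{eq:rank} reads
\begin{equation}\label{eq:base}
\la p,q\ra+\la g,q\ra+2\sum_{k<l}\la g_k,g_l\ra+2\hom(G,G)\le2N .
\end{equation}
All terms on the left are non-negative, by \eqref{eq:samephase} and the hypothesis. In particular $N\ge1$.

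As $\cH$ is not positive semidefinite, $\la g_k,g_l\ra=0$ only if $g_k$ and $g_l$ are proportional and isotropic. Moreover, $\la g_k,g_l\ra\ne1$. Otherwise one of the two classes is isotropic, and by Theorem \ref{thm:known}.\eqref{k:HC} so is the other. Then, say, $g_k-g_l$ is an effective root pairing negatively with $g_k$, contrary to \eqref{eq:samephase}.

Unless all $g_k$ are proportional and isotropic, we thus have $\sum_{k<l}\la g_k,g_l\ra\ge2(N-1)$. In that case \eqref{eq:base} gives $N=1$ and $\la p,q\ra=0$.

If $\la p,q\ra=0$, then by \eqref{eq:samephase} the spherical factors form a direct summand of $G$. This summand is general and its two-form is zero, so it is rigid. As $q^2=\la g,q\ra\ge0$, it must vanish. So all simple factors of $G$ have proportional classes, and $\tau_\pm(G)=(g)$. This cannot happen in case (1): there $g$ is primitive with $g^2>0$, so $G$ would be simple, contradicting Theorem \ref{thm:known}.\eqref{k:HC}.

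In the remaining case, $p=Me$ with $e$ primitive and isotropic, $M\ge N$, and $\la e,q\ra\ge1$. By \eqref{eq:base} we have $\la e,q\ra=1$. So $\cH$ is a hyperbolic plane, and $q$ is its unique effective root $s$. Now \eqref{eq:base} gives $M=N$ and $\hom(G,G)=1$. Since $\rk\eta_G=2N$, the factors $P_1,\dots,P_N$ of class $e$ are pairwise non-isomorphic, and so there are no extensions between them.

Hence each $P_k$ is a subobject or a quotient of $G$, and not both, as $G$ is indecomposable. Let $N_1$ and $N_2$ count the two kinds. In the quotient of $G$ by those of the first kind, every non-zero subobject has class $s+je$ with $j\le N_2$. This gives the first type in (1), and the second is dual.
\end{proof}

\begin{proposition}\label{prop:wall}
For a general object $G\in\cC$, each of $\tau_+(G)$ and $\tau_-(G)$ is computed from the other by a finite recursion in $\cH$.
\end{proposition}

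\begin{proof}
We use induction on the mass of $g=v(G)$. By Lemma \ref{lem:base}, we may assume that some effective root $s$ has $\la s,g\ra<0$. Choose one of smallest mass. It is the class of a simple object $S$, which must be a factor of $G$; so the search for $s$ is finite.

By \eqref{eq:samephase}, the classes of all other simple objects lie strictly on one side of the ray of $s$. Let $\tau_+(G)$ be the type that is given. After dualising, we may assume that $S$ is lowest for the order $+$, and thus highest for $-$.

We first record the effect of $\ST_S$. If $A\in\cC$ and $\Hom(A,S)=0$, there is an exact sequence
\begin{equation}\label{eq:twist}
0\to\Hom(S,A)\otimes S\to A\to\ST_S(A)\to\Ext^1(S,A)\otimes S\to0
\end{equation}
in $\cC$, and $\Hom(S,\ST_S(A))=0$. Together with the dual statement, this shows that $\ST_S$ is an exact equivalence between the subcategories of $\cC$ defined by $\Hom(-,S)=0$ and by $\Hom(S,-)=0$. These are closed under taking HN factors for $+$ and for $-$, respectively. Since $\rho_s$ reverses the orientation of $\cH_\RR$, we conclude that
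\begin{equation}\label{eq:reflect}
\tau_-(\ST_S(A))=\rho_s\,\tau_+(A).
\end{equation}

Put $i=\hom(G,S)$ and $j=\hom(S,G)$, so that $i+j\ge-\la s,g\ra>0$. Let
\[ G_0=\ker(G\to S^{\oplus i}),\qquad G_1=G/S^{\oplus j}. \]
Then $\tau_+(G)=(\tau_+(G_0),is)$ and $\tau_-(G)=(js,\tau_-(G_1))$. So we know $i$ and $\tau_+(G_0)$, and we want $j$ and $\tau_-(G_1)$. All objects below are general by Lemma \ref{lem:general}.

\emph{Case $i=0$.} The object $\ST_S(G)$ has smaller mass than $G$, and its type $\tau_-$ is given by \eqref{eq:reflect}. By induction we know its type $\tau_+$. By \eqref{eq:twist}, this is $\tau_+(G_1)$ followed by a multiple of $s$. So we know $\tau_+(G_1)$, and hence $j$. As $j>0$, induction gives $\tau_-(G_1)$.

\emph{Case $i>0$.} Put $j_0=\hom(S,G_0)$ and $G_2=G_0/S^{\oplus j_0}$. By induction we know $\tau_-(G_0)=(j_0s,\tau_-(G_2))$, and then also $\tau_+(G_2)$. We claim that
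\[ j=\max\{j_0,\ -\la s,g\ra-i\}. \]
The inequality $\ge$ is clear. If $j>j_0$, then $G=S\oplus G'$. As $G$ is general and $\eta_G=\eta_{G'}$, this forces $\Ext^1(S,G)=0$. So $i+j=-\la s,g\ra$, proving the claim.

If $j>0$, then $\tau_+(G_1)=(\tau_+(G_2),(i+j_0-j)s)$, and induction gives $\tau_-(G_1)$.

If $j=0$, then $A=\ST_S^{-1}(G)$ has smaller mass than $G$. By \eqref{eq:twist},
\[ \tau_-(A)=\bigl((i+\la s,g\ra)s,\ \tau_-(G_0)\bigr). \]
Induction gives $\tau_+(A)$, and then \eqref{eq:reflect} gives $\tau_-(G)$.
\end{proof}

\subsection{Following a path}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The formula is Theorem \ref{thm:vanishing} applied to $E^\vee$. It remains to compute the HN type of $E^\vee$ at $\sigma_w$.

By Theorem \ref{thm:known}.\eqref{k:large} and \eqref{k:dual}, the object $E^\vee$ is stable for some $\sigma_{tH,\beta}$. Join this point to the Gieseker chamber of $w$ within the region $\omega^2>2$, and continue to $\sigma_w$ as in Section \ref{sec:adapted}. We perturb the path, keeping its endpoint, so that it is piecewise linear in $\Omega$ and general. Before the endpoint, the classes whose central charges lie on any given line then span a lattice of rank at most two.

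The HN type stays constant, with continuously varying phases, until one of two events occurs. Either two adjacent phases meet, or some $v_j$ becomes a sum of classes of square at least $-2$, not all proportional, whose central charges lie on the ray of $Z(v_j)$. Both conditions are numerical. The mass of $E^\vee$ is bounded along the path, so by the support property only finitely many classes are involved. Hence there are finitely many events.

At an event, the HN factors of $E^\vee$ are general by Lemma \ref{lem:general}. The HN filtrations just before and just after are obtained by refining each factor according to one of the two orders on its lattice $\cH$. Nothing happens to a factor if $\cH$ has rank one, and otherwise Proposition \ref{prop:wall} computes the new refinement from the old one. Finally, at $\sigma_w$ we merge the entries whose phases become equal.
\end{proof}

\section{Theta divisors and examples}\label{sec:theta}

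\begin{proof}[Proof of Theorem \ref{thm:theta}]
We may take $(E,F)$ very general. Put $u=v(E^\vee)$, so that $\la u,w\ra=0$. The positive definite planes in $\Lambda_\RR$ are parametrised by the upper half-plane of points $\beta+i\omega$. Those containing $w$ form the semicircle
\[ \Gamma_w\colon\quad(\beta-\mu_w)^2+\omega^2=w^2/r_w^2,\qquad\mu_w=c_1(w)/r_w, \]
and similarly for $u$. The span of $u$ and $w$ corresponds to the point $p=\beta+i\omega$ where $\Gamma_u$ and $\Gamma_w$ meet at a right angle. By the assumption on the slope, $\mu_u<\beta<\mu_w$.

The projection of the class $\mathrm{pt}$ of a point to this plane has square
\[ \frac1{\omega^2}=\frac{r_v^2}{v^2}+\frac{r_w^2}{w^2}. \]
So $\omega^2>2$, and $p$ defines a stability condition.

We claim that $F$ is stable at $p$. If not, then by Theorem \ref{thm:known}.\eqref{k:large} it is strictly semistable at some point $q$ on the vertical ray above $p$, possibly $p$ itself. Follow the geodesic through $q$ orthogonal to $\Gamma_w$ to its foot $q'=\beta'+i\omega'\in\Gamma_w$. Then $\beta\le\beta'<\mu_w$, so $q'$ is at least as high as $p$. Hence the arc from $q$ to $q'$ stays in the region $\omega^2>2$. The line $P_\sigma\cap w^\perp$ is constant along it, so $F$ is strictly semistable at $q'$ by Theorem \ref{thm:known}.\eqref{k:heart}.

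As in the proof of Lemma \ref{lem:Fstable}, inequality \eqref{eq:rank} and Lemma \ref{lem:small} now give an isotropic class $e$ whose projection to the plane of $q'$ is $w/w^2$. We apply the Cauchy--Schwarz inequality in this plane and in its orthogonal complement. Since $e$ and $\mathrm{pt}$ are isotropic, we obtain
\[ |\la e,\mathrm{pt}\ra|\le\frac{2}{\sqrt{w^2\,\omega'^2}}<1. \]
So $e$ is orthogonal to $\mathrm{pt}$, and hence proportional to it. Then $Z(\mathrm{pt})\in\RR Z(w)$ at $q'$, which means $\beta'=\mu_w$. This contradiction proves the claim. The same argument, applied to $E$ and followed by dualising, shows that $E^\vee$ is stable at $p$.

Normalise this stability condition so that it is adapted to $F$. A shift $E'$ of $E^\vee$ then has phase $1$, and $\Ext^i(F,E')$ vanishes for $i\ne0,1$. Suppose that $f\colon F\to E'$ is non-zero, and complete it to a triangle $G\to F\to E'$. By Lemma \ref{lem:cone}, the stable factors of $G$ satisfy $\la g_i,w\ra>0$ and $\la g_i,v(E')\ra<0$. In view of \eqref{eq:rank} and \eqref{eq:pair}, this contradicts Lemma \ref{lem:core}. So $\Hom(F,E')=0$. As $\chi(F,E')=0$, all of $\Ext^*(F,E')$ vanishes, and so does $H^*(E\otimes F)$ by Serre duality.
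\end{proof}

\begin{example}\label{ex:curve}
Let $w=(0,mH,\chi)$ not be of Hilbert type. Choose $\beta\in\RR H$ with $mH\cdot\beta=\chi$. For $t\gg0$ and up to rescaling, $\sigma_{tH,\beta}$ is adapted to a general $F\in M_H(w)$. Its heart contains a shift of every slope-semistable sheaf. By Theorem \ref{thm:vanishing}, $\Ext^*(E,F)$ is therefore concentrated in at most one degree for general $(E,F)\in M_H(v)\times M_H(w)$, for every $v$ of positive rank.
\end{example}

\begin{example}
Two cohomology groups can be non-zero even if neither class is of Hilbert type. Let $\Pic X=\ZZ H$ with $H^2=2$, and let $v=w=(2,H,0)$. A general $E\in M_H(v)$ is a Lazarsfeld--Mukai bundle, given by
\[ 0\to E^\vee\to\cO_X^{\oplus2}\to L\to0, \]
where $L$ is a line bundle of degree $3$ on a curve in $|H|$. All pairings with $v$ and with $v(L)=(0,H,2)$ are even, so these classes are not of Hilbert type. By Example \ref{ex:curve}, $\Ext^*(L,F)$ is two-dimensional and sits in degree two. Since $H^*(F)=H^0(F)$ is also two-dimensional, we find $h^0(E\otimes F)=4$ and $h^1(E\otimes F)=2$.
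\end{example}

\end{document}
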